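\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\an}[1]{{#1}^{\mathrm{an}}}
\newcommand{\AN}[1]{\mathscr{#1}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Compact analytic quotients are algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a classically open invariant subset of a complex variety which has a compact analytic quotient by a reductive group is Zariski open, that its quotient is algebraic, and that there are only finitely many such subsets. Openness and finiteness also hold for meromorphic actions on arbitrary compact complex spaces. The results extend to non-separated Artin stacks and to families. In particular, analytic compactifications of $M_{g,n}$ by good moduli spaces of curves are algebraic.
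\end{abstract}

\maketitle

\section{Introduction}

Let a complex reductive group $G$ act on a complex variety $X$. An invariant subset $\AN{U}\subset\an{X}$, open in the classical topology, may admit an analytic Hilbert quotient, the analytic counterpart of a good quotient (see \S\ref{sec:prelim}). Such sets are produced by transcendental constructions, for example by K\"ahler reduction, and nothing in their definition makes them algebraic.

A.~Bia\l ynicki-Birula and A.~Sommese raised the problem of describing the invariant open sets whose quotient is compact. They solved it for geometric quotients by meromorphic actions of $\C^*$ and $\C^*\times\C^*$ on compact K\"ahler manifolds \cite{BBS83,BBS85}. Their lists are finite and consist of Zariski open sets. We show that these two conclusions hold for every group and for all analytic Hilbert quotients. In the algebraic setting the statement is as follows.

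\begin{mainthm}\label{thm:varieties}
Let a reductive group $G$ act on a scheme $X$ of finite type over $\C$. Let $\AN{U}\subset\an{X}$ be an invariant open subset with an analytic Hilbert quotient $\pi:\AN{U}\to\AN{Q}$, where $\AN{Q}$ is compact. Then $\AN{U}=\an{U}$ for a Zariski open $U\subset X$, and $\pi$ is the analytification of a good quotient $U\to M$ with $M$ a proper algebraic space. There are only finitely many such $\AN{U}$.
\end{mainthm}

The closest earlier result is due to D.~Greb \cite{Greb15}. He reaches the same conclusion when $X$ is a normal variety and the complement of $\AN{U}$ is \emph{assumed} to be an analytic subset. For semistable sets of momentum maps there are the earlier theorems of P.~Heinzner and L.~Migliorini \cite{HM01}, on smooth projective varieties, and of Greb \cite{Greb10}, under a hypothesis on the singularities. Finiteness for Zariski open subsets of normal varieties is a theorem of Bia\l ynicki-Birula \cite{BB98}. In Theorem \ref{thm:varieties} nothing is assumed about the complement of $\AN{U}$, and $X$ need not be normal, reduced, or separated. To our knowledge the openness statement is new even for smooth projective $X$.

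The setting of \cite{BBS83,BBS85} is not algebraic, and we treat it too. Let $G$ be an algebraic group with a projective completion $\overline{G}$. A holomorphic action of $G$ on a compact analytic space $\AN{X}$ is \textbf{meromorphic} if the closure of $\{(g,gx,x)\}$ in $\overline{G}\times\AN{X}\times\AN{X}$ is analytic. For instance, every holomorphic action of a connected semisimple group on a compact K\"ahler manifold is meromorphic \cite{Fujiki,Lieberman}.

\begin{mainthm}\label{thm:meromorphic}
Let an algebraic group $G$ act meromorphically on a compact analytic space $\AN{X}$.
\begin{enumerate}
\item There are only finitely many invariant open subsets $\AN{U}\subset\AN{X}$ with quasi-compact orbit space $\AN{U}/G$. Each of them is Zariski open.
\item If $G$ is reductive, this applies to every $\AN{U}$ with a compact analytic Hilbert quotient $\pi:\AN{U}\to\AN{Q}$. Moreover, the graph of $\pi$ has analytic closure in $\AN{Q}\times\AN{X}$. In particular, $\AN{Q}_{\mathrm{red}}$ lies in Fujiki's class $\mathcal{C}$ if $\AN{X}_{\mathrm{red}}$ does.
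\end{enumerate}
\end{mainthm}

Part (1) involves no reductivity, no K\"ahler form, and no separation property of the orbit space. It is really a statement about the non-separated stack $[\AN{X}/G]$, and it has an analogue for algebraic stacks and for families. Let $X\to B$ be a morphism from an algebraic stack to a separated scheme of finite type. We call an open substack $\AN{U}\subset\an{X}$ \textbf{cocompact over $B$} if each compact subset of $\an{B}$ has quasi-compact preimage in $|\AN{U}|$.

\begin{mainthm}\label{thm:open}
Let $X$ be an algebraic stack of finite type over $\C$, with quasi-compact and separated diagonal, and let $X\to B$ be as above. Only finitely many open substacks of $\an{X}$ are cocompact over $B$, and each of them is the analytification of an open substack of $X$.
\end{mainthm}

Here $B$ need not be proper, and no condition is imposed at infinity. From Theorem \ref{thm:open} we will deduce the next result, which contains the algebraicity assertions of Theorem \ref{thm:varieties}. Analytic good moduli spaces are defined in \S\ref{sec:prelim}.

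\begin{mainthm}\label{thm:good}
Let $X$ be an algebraic stack, locally of finite type over $\C$, with quasi-compact and separated diagonal. Let $\AN{U}\subset\an{X}$ be an open substack whose points have affine stabilizers in $X$, and let $\pi:\AN{U}\to\AN{Q}$ be an analytic good moduli space. Assume that either
\begin{enumerate}
\item $\AN{Q}$ is compact, and $B=\spec\C$; or
\item $X$ is of finite type, and for some $X\to B$ as above the induced map $\AN{Q}\to\an{B}$ is proper.
\end{enumerate}
Then $\AN{U}=\an{U}$ for an open substack $U\subset X$ of finite type, and $\pi$ is the analytification of a good moduli space $U\to M$, with $M$ proper over $B$.
\end{mainthm}

When $\AN{U}$ is a proper Deligne--Mumford stack, its algebraicity follows from J.~Hall's non-separated GAGA theorem \cite{Hall}. Hall deduced that analytic Deligne--Mumford modular compactifications of $M_{g,n}$ are algebraic. The stacks arising in the Hassett--Keel program, however, usually have positive-dimensional stabilizers and are not separated. M.~Fedorchuk and D.~Smyth call such compactifications weakly modular \cite{FS}. With the definitions of \S\ref{sec:applications}, we obtain

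\begin{mainthm}\label{thm:curves}
For $g\geq 2$ and $n\geq 0$, every analytic weakly modular compactification of $M_{g,n}$ is the analytification of an algebraic one. The underlying stack of curves is defined over a number field.
\end{mainthm}

\begin{rem}
The proof of openness is elementary. We cut the space into finitely many connected strata, over each of which the orbit closures form a closed family. A point lies in an invariant open set exactly when its orbit closure meets that set. For a cocompact set, this condition is both open and closed on each stratum.

Families of orbit closures go back to A.~Fujiki and D.~Lieberman \cite{Fujiki,Lieberman}, and they are the main tool of \cite{BBS83,BBS85}. To algebraize the quotient, we use the local structure theorem of J.~Alper, J.~Hall and D.~Rydh \cite{AHR20,AHR19} and the gluing method of \cite{AFS}.
\end{rem}

\subsection{Notation}
Schemes and algebraic stacks are locally of finite type over $\C$. Except in Example \ref{ex:henon}, algebraic stacks have quasi-compact and separated diagonal. A \textbf{point} is a $\C$-point. Reductive groups need not be connected. Good moduli spaces are those of \cite{Alper}.

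Analytic spaces may be non-reduced and non-Hausdorff. \textbf{Compact} means quasi-compact and Hausdorff. On the analytic side, \textbf{open} refers to the classical topology, and a \textbf{Zariski open} set is the complement of a closed analytic subset.

The analytification $\an{X}$ of an algebraic stack is obtained by analytifying a smooth presentation. For an atlas $V\to X$, the set $|\an{X}|$ of isomorphism classes of points has the quotient topology from $\an{V}$. The map $\an{V}\to|\an{X}|$ is open, and open substacks of $\an{X}$ correspond to open subsets of $|\an{X}|$.

\section{Examples}

A disc in $\mathbb{P}^1$, with $G$ trivial, shows that some compactness is needed. The examples below concern the other hypotheses.

\begin{ex}\label{ex:henon}
Let $\Z$ act on $\Aff^2$ through $f(x,y)=(y,\,y^2-x/4)$. The origin is an attracting fixed point; let $\Omega$ be its basin. The action on $\Omega\setminus\{0\}$ is free and properly discontinuous, with compact quotient. Points with $|y|>\max(|x|,2)$ escape to infinity, so $\Omega$ is not dense. Thus $[\Aff^2/\Z]^{\mathrm{an}}$ has an open substack which is a compact surface and is not Zariski open. Theorems \ref{thm:open} and \ref{thm:good} therefore fail without quasi-compactness of the diagonal.
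\end{ex}

\begin{ex}
Let $E$ be an elliptic curve, and let $f$ be a positive power of the automorphism $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of $Y=E\times E$. Let $\AN{X}$ be the quotient of $\C^*\times Y$ by $(t,y)\mapsto(2t,f(y))$. This is a compact manifold with a holomorphic $\C^*$-action, and $\AN{X}/\C^*=Y/\langle f\rangle$.

Suppose that $\Lambda\subset Y$ is compact and that $\Lambda=\bigcap_{k\in\Z}f^k(N)$ for some open set $N$. Every orbit outside $\Lambda$ meets the compact set $Y\setminus N$. Hence $Y\setminus\Lambda$ defines an invariant open subset of $\AN{X}$ with quasi-compact orbit space. We may take for $\Lambda$ any of the infinitely many periodic orbits or, for a suitable power $f$, a horseshoe \cite[\S6.5]{KH}, which is a Cantor set. So both assertions of Theorem \ref{thm:meromorphic}(1) fail for non-meromorphic actions.
\end{ex}

\begin{ex}
Let $X$ be the affine line with every integer point doubled, and let $B=\Aff^1$. Removing the first copy of each integer leaves an open subset of $\an{X}$ that maps isomorphically to $\an{B}$. It is not Zariski open. So in Theorems \ref{thm:open} and \ref{thm:good}(2), ``of finite type'' cannot be weakened to ``locally of finite type''.
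\end{ex}

\section{Preliminaries}\label{sec:prelim}

A subset of a compact analytic space is \textbf{constructible} if it is a finite union of differences of closed analytic subsets. We use the following standard facts \cite{Loj}. Closed analytic subsets of a compact space satisfy the descending chain condition. The closure of a constructible set is analytic. Holomorphic maps between compact spaces send closed analytic sets to closed analytic sets, and constructible sets to constructible sets.

A constructible subset of a scheme of finite type has the same closure in the Zariski and classical topologies. It is therefore open in one if and only if it is open in the other \cite[Exp.~XII, \S2]{SGA1}.

Let a reductive group $G$ act holomorphically on an analytic space $\AN{Z}$. An \textbf{analytic Hilbert quotient}, also called a semistable quotient, is an invariant morphism $\pi:\AN{Z}\to\AN{Q}$ to a Hausdorff analytic space such that $\mathcal{O}_{\AN{Q}}=(\pi_*\mathcal{O}_{\AN{Z}})^G$ and $\AN{Q}$ is covered by Stein open sets with Stein preimages. Preimages of subsets of $\AN{Q}$ are called \textbf{saturated}. The next proposition collects what we need from \cite{Snow,Heinzner,HMP}; see \cite{HH} for non-reduced spaces.

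\begin{prop}\label{prop:stein}
Let a reductive group $G$ act holomorphically on a Stein space $\AN{Z}$.
\begin{enumerate}
\item\label{it:exists} There is an analytic Hilbert quotient $\pi:\AN{Z}\to\AN{Z}\git G$, and $\AN{Z}\git G$ is Stein. The map $\pi$ is surjective and universal among invariant morphisms to Hausdorff analytic spaces. It remains an analytic Hilbert quotient after taking the product with a Hausdorff space on which $G$ acts trivially.
\item\label{it:closed} The image of a closed invariant subset is closed, and it is analytic if the subset is.
\item\label{it:orbit} Each fiber contains exactly one closed orbit. This orbit has reductive stabilizers and lies in the closure of every orbit in the fiber.
\item\label{it:affine} If $G$ acts algebraically on $\spec A$, then $\an{(\spec A)}\git G=\an{(\spec A^G)}$.
\item\label{it:KN} Suppose that $\AN{Z}$ is reduced. Let $\rho$ be a smooth strictly plurisubharmonic exhaustion, invariant under a maximal compact subgroup. On each fiber of $\pi$, the function $\rho$ attains its minimum only at points of the closed orbit.
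\end{enumerate}
\end{prop}

For representations, \eqref{it:affine} is due to D.~Luna \cite{Luna76}. In general, embed $\spec A$ in a representation $T$, with ideal generated by a finite-dimensional $G$-module $N$. Luna's theorem for $T\oplus N^\vee$ shows that the sheaf of holomorphic covariants with values in $N$ is generated by polynomial ones, and \eqref{it:affine} follows by exactness of invariants.

\begin{defn}
A morphism $\pi:\AN{U}\to\AN{Q}$ from an analytic stack to a Hausdorff analytic space is an \textbf{analytic good moduli space} if, locally on $\AN{Q}$, it has the form $[\AN{Z}/G]\to\AN{Z}\git G$ with $\AN{Z}$ Stein and $G$ reductive.
\end{defn}

If $\AN{Z}\to\AN{Q}$ is an analytic Hilbert quotient, then $[\AN{Z}/G]\to\AN{Q}$ is an analytic good moduli space.

\begin{lem}\label{lem:qc}
Let $\pi:\AN{U}\to\AN{Q}$ be an analytic good moduli space. Then compact subsets of $\AN{Q}$ have quasi-compact preimage in $|\AN{U}|$.
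\end{lem}

\begin{proof}
The map $|\AN{U}|\to\AN{Q}$ is closed by Proposition \ref{prop:stein}\eqref{it:closed}. By \eqref{it:orbit}, an open set that contains the closed point of a fiber contains the whole fiber, so the fibers are quasi-compact. Under a closed map with quasi-compact fibers, quasi-compact sets have quasi-compact preimages.
\end{proof}

\section{Algebraicity of open substacks}\label{sec:main}

Theorems \ref{thm:varieties}--\ref{thm:good} rest on two propositions. For a subset $E$ of a product $\overline{V}\times\overline{V}$ and a point $s\in\overline{V}$, write $E_s=\{v:(v,s)\in E\}$.

\begin{prop}[Stratification]\label{prop:strat}
Let $\overline{V}$ be a compact analytic space and let $E\subset\overline{V}\times\overline{V}$ be constructible. There is a finite partition of $\overline{V}$ into sets $S$, each Zariski open in an irreducible closed analytic subset, such that
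\[
\Gamma_S:=\{(v,s)\in\overline{V}\times S : v\in\overline{E_s}\}
\]
is constructible and closed in $\overline{V}\times S$.
\end{prop}

\begin{prop}[Algebraization of the quotient]\label{prop:gms}
Let $U$ be an algebraic stack of finite type with affine stabilizers, and let $\pi:\an{U}\to\AN{Q}$ be an analytic good moduli space. Then $\pi$ is the analytification of a good moduli space $U\to M$, where $M$ is a separated algebraic space of finite type. Moreover, there are a reductive group $H$, an affine $H$-scheme $\spec A$, and an \'etale cover $\spec A^H\to M$ over which $U$ becomes $[\spec A/H]$.
\end{prop}

We prove these at the end of the section, after deriving the theorems from them. The main step is the following lemma.

\begin{lem}\label{lem:key}
Let $V$ be a Zariski open subset of a compact analytic space $\overline{V}$. Let $E\subset V\times V$ be an equivalence relation which is constructible in $\overline{V}\times\overline{V}$, and assume that $q:V\to V/E$ is open. Let $\beta:V/E\to\AN{B}$ be a continuous map to a Hausdorff space. Let $\AN{U}\subset V/E$ be an open set such that $\AN{U}\cap\beta^{-1}(C)$ is quasi-compact for every compact $C\subset\AN{B}$. Then $q^{-1}(\AN{U})$ is a union of sets $S\cap V$, where $S$ runs through some of the strata of Proposition \ref{prop:strat}.
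\end{lem}

\begin{proof}
Put $\widetilde{\AN{U}}=q^{-1}(\AN{U})$ and fix a stratum $S$. The set $S\cap V$ is Zariski open in an irreducible analytic set, so it is connected. It therefore suffices to show that its open subset $S\cap\widetilde{\AN{U}}$ is also closed.

Let $s_i\in S\cap\widetilde{\AN{U}}$ converge to $s\in S\cap V$. The points $\beta q(s_i)$ and $\beta q(s)$ form a compact set $C$. Each point of $\widetilde{\AN{U}}$ has a compact neighborhood in $\widetilde{\AN{U}}$. Since $q$ is open, the images of finitely many of these neighborhoods cover $\AN{U}\cap\beta^{-1}(C)$. So there is a compact set $K\subset\widetilde{\AN{U}}$ that meets every class $E_{s_i}$.

Choose $k_i\in K\cap E_{s_i}$. After passing to a subsequence, $k_i$ converges to some $k\in K$. The points $(k_i,s_i)$ lie in $\Gamma_S$, which is closed in $\overline{V}\times S$. Hence $k\in\overline{E_s}$. Since $\widetilde{\AN{U}}$ is a neighborhood of $k$, it meets $E_s$. Since it is a union of classes, it contains $s$.
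\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meromorphic}]
The set $\{(g,gx,x)\}$ is the part of its closure that lies over $G$, so it is constructible. Its image $E\subset\AN{X}\times\AN{X}$, the orbit relation, is then constructible as well. Apply Lemma \ref{lem:key} with $V=\overline{V}=\AN{X}$ and with $\AN{B}$ a point. Every $\AN{U}$ as in (1) is a union of strata of one finite partition, so there are finitely many of them. The complement of $\AN{U}$ is closed and constructible, hence analytic. This proves (1).

In the situation of (2), the space $\AN{U}/G$ is quasi-compact by Lemma \ref{lem:qc}. Let $Z$ be an irreducible component of $\AN{X}$ that meets $\AN{U}$, and let $S$ be the stratum which is dense in $Z$. Then $S$ meets $\AN{U}$, so $S\subset\AN{U}$.

The closure $\Gamma$ of $\Gamma_S$ in $\AN{X}\times Z$ is analytic, and it is invariant under the action of $G$ on the first factor. By Proposition \ref{prop:stein}\eqref{it:exists} and \eqref{it:closed}, the image $\Gamma'$ of $\Gamma\cap(\AN{U}\times Z)$ in $\AN{Q}\times Z$ is a closed analytic set. Its fiber over $s\in S$ is $\pi(\overline{Gs}\cap\AN{U})=\{\pi(s)\}$. So the graph of $\pi|_S$ equals $\Gamma'\cap(\AN{Q}\times S)$, and it has analytic closure. As $Z$ varies, these graphs are dense in the graph of $\pi$. Finally, $\AN{Q}_{\mathrm{red}}$ is a meromorphic image of a union of components of $\AN{X}_{\mathrm{red}}$, and the class $\mathcal{C}$ is stable under passing to closed subspaces and meromorphic images.
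\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
Choose an affine atlas $V\to X$ and a projective completion $\overline{V}$ of $V$. The algebraic space $V\times_XV$ is of finite type, because the diagonal of $X$ is quasi-compact. By Chevalley's theorem, the image $E$ of its points in $V(\C)\times V(\C)$ is constructible. We have $\an{V}/E=|\an{X}|$.

By Lemma \ref{lem:key}, the preimage in $\an{V}$ of a cocompact $\AN{U}$ is a union of members of a fixed finite partition. This gives finiteness. By Chow's theorem, the members of the partition are algebraically constructible. The preimage of $\AN{U}$ is thus constructible and classically open, hence Zariski open. It is stable under the groupoid $V\times_XV\rightrightarrows V$, so it descends to an open substack $U\subset X$ with $\an{U}=\AN{U}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:good}]
By Lemma \ref{lem:qc}, $\AN{U}$ is cocompact over $B$. In case (1), the quasi-compact set $|\AN{U}|$ lies in the analytification of an open substack of finite type, and we replace $X$ by that substack. Theorem \ref{thm:open} now gives $\AN{U}=\an{U}$. Proposition \ref{prop:gms} gives a separated good moduli space $U\to M$ with $\an{M}=\AN{Q}$.

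The map $U\to B$ factors through $M$ \cite[Thm.~4.16]{Alper}, and $\an{M}\to\an{B}$ is proper. By Chow's lemma for algebraic spaces and \cite[Exp.~XII, Prop.~3.2]{SGA1}, $M\to B$ is proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:varieties}]
The stack $[X/G]$ is of finite type, has affine stabilizers, and has quasi-compact and separated diagonal. Apply Theorem \ref{thm:good}(1) to $[\AN{U}/G]$. We obtain a Zariski open $U\subset X$ and a good moduli space $[U/G]\to M$ with $M$ proper. This says precisely that $U\to M$ is a good quotient. Finiteness follows from Lemma \ref{lem:qc} and Theorem \ref{thm:open}.
\end{proof}

It remains to prove the two propositions.

\begin{proof}[Proof of Proposition \ref{prop:strat}]
The required property passes from $S$ to its Zariski open subsets. By noetherian induction, it is enough to find one non-empty Zariski open $S$ with this property in any given irreducible closed analytic set $Z\subset\overline{V}$.

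Write $E\cap(\overline{V}\times Z)$ as a finite union of sets $A_j\setminus B_j$, where $A_j$ is irreducible and $B_j\subsetneq A_j$ are closed analytic sets. Let $p$ be the projection to $Z$, and let $J$ be the set of $j$ with $p(A_j)=Z$. For $j\in J$, put $d_j=\dim A_j-\dim Z$. Let $B_j'\subset B_j$ be the set of points at which the fiber of $B_j\to Z$ has dimension at least $d_j$. By the Cartan--Remmert semicontinuity theorem, $B_j'$ is a closed analytic set. All non-empty fibers of $B'_j\to Z$ have dimension at least $d_j$, so
\[
\dim p(B'_j)\leq\dim B_j-d_j<\dim Z .
\]
Hence
\[
S=Z\setminus\Bigl(\bigcup_{j\notin J}p(A_j)\cup\bigcup_{j\in J}p(B'_j)\Bigr)
\]
is a non-empty Zariski open subset of $Z$.

Let $s\in S$ and $j\in J$. The fiber $(A_j)_s$ has dimension at least $d_j$ at each of its points. The fiber $(B_j)_s$ is empty or has dimension less than $d_j$. So $(A_j\setminus B_j)_s$ is dense in $(A_j)_s$. It follows that
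\[
\Gamma_S=(\overline{V}\times S)\cap\bigcup_{j\in J}A_j ,
\]
which is constructible and closed in $\overline{V}\times S$.
\end{proof}

A point of a stack $X$ of finite type is closed in $|X|$ if and only if it is closed in $|\an{X}|$, since its preimage in an atlas is constructible. We need one further consequence of Proposition \ref{prop:strat}.

\begin{lem}\label{lem:closedpts}
Let $Y\to X$ be a morphism from a scheme of finite type to a stack of finite type. The points of $Y$ whose image is closed in $X$ form a constructible set.
\end{lem}

\begin{proof}
Keep the notation of the proof of Theorem \ref{thm:open}, and let $\Gamma$ be the union of the sets $\Gamma_S$. A point $v\in V$ has non-closed image if and only if $E_v$ is not closed in $V$. This happens if and only if $v$ lies in the second projection of the constructible set $(\Gamma\cap(V\times V))\setminus E$. This settles the case $Y=V$. In general, pull back to $Y\times_XV$ and take the image in $Y$.
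\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gms}]
\textbf{Local charts.} Let $x$ be a closed point of $U$. By Proposition \ref{prop:stein}\eqref{it:orbit}, $\an{\Aut(x)}$ is the complexification of a compact group. So all representations of the affine group $\Aut(x)$ are semisimple, and $\Aut(x)$ is reductive.

We now use the local structure theorem \cite[Thm.~1.1]{AHR20}, \cite[Thm.~1.1]{AHR19}. It applies to a point with linearly reductive stabilizer on a stack of finite type with affine stabilizers and separated diagonal. It provides a reductive group $H$ and a representable \'etale morphism
\[
f:\mathcal{W}=[\spec A/H]\longrightarrow U
\]
which sends a closed point $w$ to $x$ and is an isomorphism on stabilizers at $w$. Put $W=\spec A^H$. By Proposition \ref{prop:stein}\eqref{it:exists} and \eqref{it:affine}, there is a commutative square
\begin{equation}\label{eq:square}
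\begin{array}{ccc}
\an{\mathcal{W}} & \xrightarrow{\ \an{f}\ } & \an{U}\\
\big\downarrow & & \big\downarrow\\
\an{W} & \xrightarrow{\ \ h\ \ } & \AN{Q}.
\end{array}
\end{equation}

Call a point of $W$ \emph{regular} if the closed point $w'$ of $\mathcal{W}$ above it has closed image in $U$ and $\Aut(w')\to\Aut(f(w'))$ is bijective. By Proposition \ref{prop:luna}, a regular point has a classical neighborhood on which $h$ is an open embedding and over which \eqref{eq:square} is cartesian. All points of such a neighborhood are regular. So the regular points form a classically open set.

This set is also constructible. Indeed, it is the image of the set of points of $\spec A$ which have closed image in both $\mathcal{W}$ and $U$, and at which $f$ is surjective on stabilizers. The first condition is constructible by Lemma \ref{lem:closedpts}. The second is constructible by Chevalley's theorem, applied to the map of inertia groups over $\spec A$.

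Hence the regular points form a Zariski open set. After replacing $W$ by an affine neighborhood of the image of $w$, we may assume that all points are regular.

Every point of $U$ has a closed point in its closure, so finitely many such charts cover $U$. Their disjoint union again has the form $[\spec A/H]$, with $H$ the product of the groups involved. We may thus assume that $f$ is surjective, that $h$ is a surjective local isomorphism, and that \eqref{eq:square} is cartesian.

\smallskip\noindent\textbf{The relation.} Write $\mathcal{R}=\mathcal{W}\times_U\mathcal{W}=[Y/H]$, where $Y=\spec A\times_U\mathcal{W}$ is an algebraic space, \'etale and of finite type over $\spec A$. By \eqref{eq:square},
\begin{equation}\label{eq:Y}
\an{Y}=\an{(\spec A)}\times_{\AN{Q}}\an{W},
\end{equation}
with $H$ acting on the first factor. This space is Hausdorff. The diagonal of $Y$ over $\spec A$ is therefore an open immersion with classically closed image, so $Y$ is separated. Apply Zariski's Main Theorem \cite[Thm.~16.5]{LMB} to the first projection $\mathcal{R}\to\mathcal{W}$. It exhibits $Y$ as an invariant open subscheme of an affine $H$-scheme $\overline{Y}$ which is finite over $\spec A$.

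We claim that $Y$ is saturated in $\overline{Y}$. Let $y=(a,b)$ be a point of \eqref{eq:Y}. The closure of $Hy$ in $\an{Y}$ is $\overline{Ha}\times\{b\}$. This is the image of a continuous section of $\an{\overline{Y}}\to\an{(\spec A)}$ over the closed set $\overline{Ha}$, so it is closed in $\an{\overline{Y}}$. Thus $Y$ contains the closed orbit in the fiber of $\overline{Y}\to\overline{Y}\git H$ through $y$. Being open and invariant, $Y$ contains that entire fiber. This proves the claim.

It follows that $Y$ has a good quotient $R$, an open subscheme of $\overline{Y}\git H$. The two projections $\mathcal{R}\rightrightarrows\mathcal{W}$ induce morphisms $R\rightrightarrows W$. By \eqref{eq:Y} and Proposition \ref{prop:stein}\eqref{it:affine}, both $\an{R}$ and $\an{W}\times_{\AN{Q}}\an{W}$ are analytic Hilbert quotients of $\an{Y}$. Hence
\[
\an{R}=\an{W}\times_{\AN{Q}}\an{W},
\]
compatibly with the two maps to $\an{W}$.

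\smallskip\noindent\textbf{The quotient.} As $\AN{Q}$ is Hausdorff, $\an{R}\to\an{W}\times\an{W}$ is a closed embedding. By \cite[Exp.~XII, Props.~3.1 and 3.2]{SGA1}, $R\to W\times W$ is a closed immersion and its two projections are \'etale. Reflexivity, symmetry and transitivity each assert that a certain morphism factors through the closed subscheme $R$, and this can be checked after analytification. So $R$ is an \'etale equivalence relation. Its quotient $M=W/R$ is a separated algebraic space of finite type, and $\an{M}=\AN{Q}$.

The two composites $\mathcal{R}\rightrightarrows\mathcal{W}\to M$ agree, so $\mathcal{W}\to M$ descends to a morphism $U\to M$, whose analytification is $\pi$. The induced map $\mathcal{W}\to U\times_MW$ is a morphism between stacks that are representable and \'etale over $U$. It is an isomorphism after analytification, hence an isomorphism. Thus $U\to M$ pulls back to $[\spec A/H]\to\spec A^H$ along the \'etale cover $W\to M$. By \cite[Prop.~4.7]{Alper}, it is a good moduli space.
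\end{proof}

\section{Applications}\label{sec:applications}

We begin with K\"ahler reduction. Let a reductive group $G$, with maximal compact subgroup $K$, act on a variety $X$. Suppose that $\an{X}$ carries a $K$-invariant K\"ahler structure with a momentum map $\mu$. Put
\[
X(\mu)=\{x\in\an{X}:\overline{Gx}\cap\mu^{-1}(0)\neq\emptyset\}.
\]
We impose no condition on the singularities of $X$, or on the K\"ahler structure at infinity.

\begin{cor}
If $\mu^{-1}(0)$ is compact, then $X(\mu)$ is Zariski open in $X$ and has a good quotient. This quotient is a proper algebraic space whose analytification is homeomorphic to $\mu^{-1}(0)/K$. As the K\"ahler structure and $\mu$ vary, only finitely many such sets $X(\mu)$ occur.
\end{cor}

\begin{proof}
By \cite{HL}, $X(\mu)$ is open and has an analytic Hilbert quotient homeomorphic to $\mu^{-1}(0)/K$. Apply Theorem \ref{thm:varieties}.
\end{proof}

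We now turn to Theorem \ref{thm:curves}. Fix $g\geq2$ and $n\geq0$. Let $C_n$ be the stack of all proper, possibly non-reduced, curves with $n$ marked points. It is algebraic and locally of finite type, has quasi-compact and separated diagonal, and is defined over $\Q$ \cite[App.~B]{Smyth}. Its analytification is the stack of proper flat analytic families of $n$-pointed curves \cite[\S5]{Hall}. Let $V_{g,n}\subset C_n$ be the reduced closure of $M_{g,n}$. Both $C_n$ and $V_{g,n}$ are used as ambient stacks in the literature, and we let $X$ denote either one.

\begin{defn}
An \textbf{algebraic weakly modular compactification} of $M_{g,n}$ is a non-empty open substack of $X$ of finite type, whose points lie in $V_{g,n}$, and which has a proper good moduli space.

An \textbf{analytic weakly modular compactification} of $M_{g,n}$ is a non-empty open substack of $\an{X}$, whose points lie in $V_{g,n}$, and which has a compact analytic good moduli space.
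\end{defn}

\begin{lem}\label{lem:aut}
The points of $V_{g,n}$ have affine stabilizers.
\end{lem}

\begin{proof}
Let $C$ be the curve underlying such a point. It is a flat limit of smooth connected curves of genus $g$, so it is connected and $\chi(\mathcal{O}_C)=1-g\neq0$. Suppose that $\Aut(C)$ is not affine. By \cite{Rosenlicht}, it then contains a non-trivial connected commutative subgroup $D$ with $\mathcal{O}(D)=\C$.

Every finite-dimensional representation of $D$ is trivial. If $D$ fixed all points of $C$, it would act trivially on each $\mathcal{O}_{C,x}/\mathfrak{m}_x^k$, and hence on $C$. So $D$ has a one-dimensional orbit. This orbit carries only constant functions, so it is an elliptic curve. Since $D$ fixes the singular points of $C_{\mathrm{red}}$ and $C$ is connected, the orbit is all of $C_{\mathrm{red}}$.

Let $\mathcal{N}$ be the nilradical of $\mathcal{O}_C$. The sheaves $\mathcal{N}^i/\mathcal{N}^{i+1}$ on $C_{\mathrm{red}}$ are translation invariant, so they are locally free of degree zero. This gives $\chi(\mathcal{O}_C)=0$, a contradiction.
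\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Let $\AN{U}\subset\an{X}$ be an analytic weakly modular compactification. By Lemma \ref{lem:aut} and Theorem \ref{thm:good}(1), $\AN{U}=\an{U}$ for an algebraic weakly modular compactification $U$, and the moduli spaces correspond.

Choose an open substack $X'\subset X$ of finite type which is defined over $\Q$ and contains $U$. For $\sigma\in\Aut(\C)$, the conjugate $U^\sigma\subset X'$ has a proper good moduli space with an \'etale presentation as in Proposition \ref{prop:gms}. By Proposition \ref{prop:stein}\eqref{it:affine} and Lemma \ref{lem:qc}, $|\an{(U^\sigma)}|$ is quasi-compact. By Theorem \ref{thm:open}, $U$ has only finitely many conjugates. It is therefore defined over a number field.
\end{proof}

\appendix

\section{Luna's lemma}

In \S\ref{sec:main} we used a version, for analytic stacks, of Luna's fundamental lemma \cite{Luna73}. For equivariant maps of Stein spaces it is part of the holomorphic slice theorem \cite{Snow,Heinzner}. We include that case, using Heinzner's orbit-convex neighborhoods, and then reduce to it.

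\begin{lem}\label{lem:luna}
Let $G$ be reductive and let $\phi:\AN{Z}\to\AN{Z}'$ be an equivariant local isomorphism of Stein $G$-spaces. Suppose that $\phi$ maps a closed orbit $O$ bijectively onto a closed orbit $O'$. Then $\phi$ maps a saturated open neighborhood of $O$ isomorphically onto a saturated open neighborhood of $O'$.
\end{lem}

\begin{proof}
Since $\phi$ is a local isomorphism, the assertion is topological, and we may assume that the spaces are reduced. Let $K\subset G$ be a maximal compact subgroup, with Lie algebra $\mathfrak{k}$. Let $\rho$ be a smooth, $K$-invariant, strictly plurisubharmonic exhaustion of $\AN{Z}'$. For $\xi\in\mathfrak{k}$ and $z\in\AN{Z}'$, the function $\zeta\mapsto\rho(\exp(\zeta\xi)z)$ is subharmonic and depends only on $\operatorname{Im}\zeta$. Hence $t\mapsto\rho(\exp(it\xi)z)$ is convex.

Let $m$ be the minimum of $\rho$ on the fiber of $\AN{Z}'\to\AN{Z}'\git G$ that contains $O'$. By Proposition \ref{prop:stein}\eqref{it:KN}, it is attained exactly on a compact $K$-invariant set $L'\subset O'$. Let $L\subset O$ be the corresponding compact set. Since $\phi$ is injective on $L$, it is injective on some $K$-invariant open neighborhood $N$ of $L$. By compactness, there are $\varepsilon>0$ and a saturated open $\Omega\supset O'$ such that
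\[
D':=\Omega\cap\{\rho<m+\varepsilon\}\subset\phi(N).
\]
Put $D=N\cap\phi^{-1}(D')$. Both $D$ and $D'$ are $K$-invariant.

We claim that $\phi$ is injective on $G\cdot D$. Suppose that $a,b\in D$ and $\phi(ga)=\phi(b)$, and write $g=k\exp(i\xi)$ with $k\in K$ and $\xi\in\mathfrak{k}$. The path $\exp(it\xi)\phi(a)$, for $0\leq t\leq1$, has both endpoints in $D'$. By convexity it stays in $D'$, so it lifts to a path in $D$ starting at $a$. As $\AN{Z}$ is Hausdorff, this lift coincides with $\exp(it\xi)a$. Hence $ga\in D$, and so $ga=b$. This proves the claim.

By Proposition \ref{prop:stein}\eqref{it:closed} and \eqref{it:orbit}, every invariant open neighborhood of a closed orbit contains a saturated one. Choose a saturated open neighborhood $\Omega_1\subset G\cdot D$ of $O$, and then a saturated open neighborhood $\Omega_1'\subset\phi(\Omega_1)$ of $O'$. The set $\Omega_1\cap\phi^{-1}(\Omega_1')$ is saturated, and $\phi$ maps it isomorphically onto $\Omega'_1$.
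\end{proof}

\begin{prop}\label{prop:luna}
Let $U$ be an algebraic stack and let $\pi:\an{U}\to\AN{Q}$ be an analytic good moduli space. Let $f:\mathcal{W}=[\spec A/H]\to U$ be representable and \'etale, with $H$ reductive. Put $W=\spec A^H$, and let $h:\an{W}\to\AN{Q}$ be the induced map. Suppose that $w\in\mathcal{W}$ and $f(w)$ are closed points and that $\Aut(w)\to\Aut(f(w))$ is bijective. Then the image of $w$ in $\an{W}$ has an open neighborhood on which $h$ is an open embedding and over which the square \eqref{eq:square} is cartesian.
\end{prop}

\begin{proof}
Choose an open neighborhood $\AN{Q}_1$ of $\pi(f(w))$ over which $\pi$ has the form $[\AN{Z}'/G]\to\AN{Z}'\git G$, with $\AN{Z}'$ Stein and $G$ reductive. The graph of $h$ embeds $\AN{W}_1=h^{-1}(\AN{Q}_1)$ as a closed subspace of $\an{W}\times\AN{Q}_1$, so $\AN{W}_1$ is Stein. For the same reason, its preimage $\AN{Y}\subset\an{(\spec A)}$ is Stein. Put
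\[
\AN{Z}=[\AN{Y}/H]\times_{[\AN{Z}'/G]}\AN{Z}',\qquad
\AN{P}=\AN{Y}\times_{[\AN{Z}'/G]}\AN{Z}'.
\]
Since $f$ is representable and \'etale, $\AN{Z}$ is an analytic $G$-space, a priori not Hausdorff, and $\phi:\AN{Z}\to\AN{Z}'$ is an equivariant local isomorphism. We have $[\AN{Z}/G]=[\AN{Y}/H]$.

The space $\AN{P}$ is a principal $G$-bundle over $\AN{Y}$. An embedding $G\subset\mathrm{SL}_r$ realizes it as a closed subspace of a vector bundle over $\AN{Y}$, so $\AN{P}$ is Stein. It is also a principal $H$-bundle over $\AN{Z}$, so all its $H$-orbits are closed. By Proposition \ref{prop:stein}, both $\AN{P}\git H$ and $\AN{Z}$ are the orbit space $\AN{P}/H$, equipped with the sheaf of invariant functions. Hence $\AN{Z}$ is Stein. The universal property then gives $\AN{Z}\git G=\AN{W}_1$.

The hypotheses on $w$ say that $\phi$ maps the corresponding closed orbit of $\AN{Z}$ bijectively onto a closed orbit of $\AN{Z}'$. The result now follows from Lemma \ref{lem:luna}.
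\end{proof}

\end{document}
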